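\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Orb}{\mathsf{O}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\git}{/\!\!/}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theoremin}{Theorem}
\newtheorem{corollaryin}{Corollary}
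\newtheorem{definitionin}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}
\newtheorem*{clm}{Claim}
\newtheorem*{rmk}{Remark}

\title{K\"ahler Ricci flow on Fano quotients of linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Toric Fano manifolds are quotients of vector spaces by tori, and all of them carry K\"ahler Ricci solitons. We extend this theorem of Wang and Zhu to quotients by an arbitrary connected reductive group. The hypothesis is an explicit lower bound on the multiplicities of the irreducible summands of dimension at least two. As a consequence, the K\"ahler Ricci flow converges on smooth Fano quiver moduli with many arrows, and for each dimension vector all but finitely many Kronecker moduli spaces are K\"ahler Einstein. The same estimates produce Ricci flat K\"ahler cone metrics on affine quotients, among them the local models of all singularities of moduli spaces of vector bundles on curves of large genus.
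\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves the convergence of the K\"ahler Ricci flow on a class of Fano manifolds defined by geometric invariant theory. The class contains manifolds of arbitrarily large dimension, Picard number and complexity. Here the complexity of a variety with a reductive group action is the codimension of a general orbit of a Borel subgroup.

Calabi's problem asks which Fano manifolds carry a KE (K\"ahler Einstein) metric. Tian settled it for surfaces~\cite{Tian90}. Chen and Wang~\cite{CW} gave a flow proof of his theorem, with the higher dimensional problem in view. Their plan has two parts: reduce the convergence of the flow to a property of plurianticanonical sections, and then verify that property.

The first part is now complete. The partial $C^0$-estimate and the Hamilton--Tian conjecture hold in all dimensions (\cite{CW20}, \cite{Bam}), and existence is equivalent to K-polystability (\cite{CDS}, \cite{Tian15}, \cite{CSW}). The second part is understood only for special families; see the problem list~\cite{XZ}, and \cite{CDD}, \cite{LX} for recent work on complete intersections. Among varieties with a large symmetry group, the basic result is the theorem of Wang and Zhu~\cite{WZ} that every toric Fano manifold has a KRS (K\"ahler Ricci soliton). There are also combinatorial criteria for spherical varieties~\cite{Del} and for torus actions of complexity one~\cite{IS}. These rest on a classification of the invariant valuations, which is not available in high complexity.

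A toric manifold is a quotient of a vector space by a torus. We allow any connected reductive group $G$. Let $V_1,\dots,V_q$ be irreducible representations of $G$, and put
\begin{align*}
 W=\bigoplus_{i=1}^q V_i^{\oplus m_i},\qquad N_i=\dim V_i,\qquad D=\sum_{i=1}^q N_i^2,
\end{align*}
where $m_i\geq 1$. We always replace $G$ by its image in $\GL(W)$. Let $\theta$ be the character $\det W$, and define
\begin{align*}
 R_k=\{s\in\C[W] \mid s(gx)=\theta(g)^k s(x)\ \text{for all } g\in G\},\qquad
 X=W\git_\theta G=\Proj\bigoplus_{k\geq 0}R_k .
\end{align*}

\begin{definitionin}
The representation $W$ is called positive if some central one parameter subgroup of $G$ acts on it with positive weights. It is called free in codimension one if the quotient map restricts to a principal $G$-bundle $W^f\to X^f$ between open sets whose complements in $W$ and in $X$ have codimension at least two.
\label{def: free}
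\end{definitionin}

The first condition makes $X$ projective. The second identifies $R_k$ with $H^0(K_X^{-k})$, and it is automatic when all the $m_i$ are large (Lemma~\ref{lem: free}).

\begin{theoremin}
Suppose $W$ is positive and free in codimension one, and
\begin{align}
 m_i\geq 3000D^3\qquad\text{whenever } N_i\geq 2.
 \label{eqn: large}
\end{align}
Then $X$ is a $\Q$-Fano variety and admits a KRS metric. If $q=1$, this metric is KE. If $X$ is smooth, then the K\"ahler Ricci flow starting from any metric in $2\pi c_1(X)$ converges to the soliton, modulo automorphisms.
\label{thm: main}
\end{theoremin}

When $G$ is a torus, condition (\ref{eqn: large}) is empty and we recover the theorem of Wang and Zhu. For nonabelian $G$, the standard smooth examples are quiver moduli (\cite{King}, \cite{FRS}).

\begin{corollaryin}
Let $Q$ be an acyclic quiver with a dimension vector $(a_\alpha)$, all $a_\alpha\geq1$. Let $D=\sum (a_\alpha a_\beta)^2$, summed over the pairs of adjacent vertices. Suppose any two adjacent vertices are joined by at least $3000D^3$ arrows. Then the moduli space of representations which are semistable for the canonical stability condition admits a KRS metric.

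In particular, the Kronecker moduli space
\begin{align*}
 N(m;a,b)=\Hom(\C^a,\C^b)^{\oplus m}\git_\theta(\GL_a\times\GL_b)
\end{align*}
is KE for $m\geq 3000(ab)^6$. If moreover $a$ and $b$ are coprime, it is smooth and the K\"ahler Ricci flow on it converges to a KE metric.
\label{cor: quiver}
\end{corollaryin}

In this range, the complexity of $N(m;a,b)$ under its natural symmetry group $\GL_m$ is at least $\frac12 ab(ab-1)-(a^2+b^2-2)$. This number is $4$ for $(a,b)=(2,3)$ and is unbounded in general.

There is a parallel statement for affine quotients.

\begin{theoremin}
Let $H$ be a connected reductive group, and let $W=\bigoplus V_i^{\oplus m_i}$ be a representation of $H$ with trivial determinant, where the $V_i$ are irreducible. If $m_i\geq 3000D^3$ for every $i$, then $\Spec\C[W]^H$ admits a Ricci flat K\"ahler cone metric.
\label{thm: cone}
\end{theoremin}

\begin{corollaryin}
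Let $M$ be the moduli space of semistable bundles of rank $r$ with fixed determinant on a smooth projective curve of genus $g>3000r^{12}$. Then every point of $M$ has a neighborhood biholomorphic to a neighborhood of the vertex of a Ricci flat K\"ahler cone.
\label{cor: bundles}
\end{corollaryin}

Let us describe the proof. The group $\hG=\prod\GL_{m_i}$ acts on $X$ with an open orbit. This orbit is a bundle over a product of Grassmannians, and its fiber is the affine homogeneous space
\begin{align*}
 \Orb=G\backslash\textstyle\prod\GL(V_i),
\end{align*}
which does not depend on the multiplicities. By a theorem of Han and Li~\cite{HL}, it suffices to compare the log discrepancy $A(v)$ of each $\hG$-invariant valuation $v$ with the mean vanishing order $S(v)$ of plurianticanonical sections. We do this without classifying the valuations, in three steps.
\begin{itemize}
\item After a twist, $v$ is nonpositive on all highest weight vectors in $\C[\Orb]$. This comes from Kempf's instability theory.
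\item A single number $t\geq0$, the pole order of a natural field of projections on $\Orb$, controls the pole of the invariant volume form.
\item The highest weight of a typical section fluctuates on the scale $\sqrt{m_i}$. This forces the mean pole order of sections to be a large multiple of $t$.
\end{itemize}
Together they give $A(v)-S(v)\geq t$.

The last step is modeled on Delcroix's criterion~\cite{Del}, by which a spherical Fano variety is KE when a certain barycenter lies deep enough in a cone. Estimating $S(v)$ by multiplying sections with powers of a fixed function is a familiar device (cf.~\cite{FO}). As far as we know, the first two steps have not been used in this problem before. They are what removes the restriction on the complexity.

\begin{rmk}
The bound (\ref{eqn: large}) is far from what one expects to be optimal, and the method needs an open orbit. It therefore says nothing about Kronecker moduli with few arrows. It also does not decide whether the spaces $M$ of Corollary~\ref{cor: bundles} are themselves KE, which is Problem~9 of~\cite{XZ}. The stability of their tangent sheaves was recently proved in~\cite{WW}.
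\end{rmk}

The paper is arranged as follows. Section 2 describes the quotients and states the known results that we use. Section 3 studies invariant valuations on plurianticanonical sections and reduces the existence problem to one integral inequality. Section 4 verifies this inequality and proves the results above.

\section{Quotients and Convergence Criteria}

\subsection{Basic Geometry of the Quotients}

Identify $V_i$ with $\C^{N_i}$. A point of $W$ is then a tuple $x=(x_i)$ of $N_i\times m_i$ matrices. Throughout, $W$ is positive and $m_i\geq N_i$ for all $i$. Put
\begin{align*}
 \Gamma=\prod\GL_{N_i},\qquad \Gamma'=\prod\SL_{N_i},\qquad \hG=\prod\GL_{m_i}.
\end{align*}
The group $G\subset\Gamma$ acts on $W$ from the left. The group $\hG$ acts from the right, and so it acts on $X$. We identify the centers of $\Gamma$ and $\hG$ with the same torus $T=(\C^*)^q$, with Lie algebra $\ft$.

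By Schur's lemma, the center of $G$ lies in $T$. Hence $G'=[G,G]\subset\Gamma'$ acts irreducibly on every $V_i$. Let
\begin{align*}
 \Orb=G\backslash\Gamma,\qquad d=\dim\Orb\leq D-1 .
\end{align*}
Since $G$ is connected and reductive, $\Orb$ is affine and has a $\Gamma$-invariant volume form $\omega$.

Let $y_i$ be the square matrix formed by the first $N_i$ columns of $x_i$, and define
\begin{align*}
 p=\prod_i(\det y_i)^{m_i}\in R_1 .
\end{align*}
Where $p\neq0$ we can write $x_i=(y_i,\,y_iz_i)$. This gives an affine chart
\begin{align*}
 \{p\neq0\}=\Orb\times\A\subset X,
\end{align*}
where $\A$ is the affine space whose coordinates are the entries of the $z_i$. In particular
\begin{align}
 n=\dim X=d+\sum_i N_i(m_i-N_i).
 \label{eqn: dim}
\end{align}
The translates of this chart under $\hG$ cover the set $X^\circ=G\backslash W^\circ$, where $W^\circ$ consists of the tuples of matrices of full rank. The set $X^\circ$ maps $\hG$-equivariantly onto a product of Grassmannians, on which the entries of the $z_i$ are the usual coordinates.

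\begin{lemma}
If $m_i>N_i+D$ for all $i$, then $W$ is free in codimension one.
\label{lem: free}
\end{lemma}

\begin{proof}
The map $W^\circ\to X^\circ$ is a principal $G$-bundle. The set $W\setminus W^\circ$ has codimension $\min_i(m_i-N_i+1)\geq D+2$. Its semistable part maps onto $X\setminus X^\circ$, and $\dim X\geq\dim W-D$. So $X\setminus X^\circ$ has codimension at least two.
\end{proof}

From now on $W$ is assumed to be free in codimension one.

\begin{lemma}
The variety $X$ is $\Q$-Fano and $R_k=H^0(K_X^{-k})$. Up to a constant factor, the section $p$ is the inverse of the rational volume form $\omega\wedge dz$.
\label{lem: fano}
\end{lemma}

\begin{proof}
Positivity gives $R_0=\C$, so $X$ is a normal projective variety. Contract the Euclidean volume form $dx$ with the vector fields coming from a basis of $\fg=\Lie G$. On $W^f$ the result trivializes the pullback of $K_{X^f}$. Since $G$ is unimodular, this trivialization transforms by the character $\theta$.

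Hence the sections of $K_{X^f}^{-k}$ are the functions of weight $\theta^k$ on $W^f$. The codimension conditions now give $R_k=H^0(K_X^{-k})$, and $K_X^{-1}$ is the ample $\Q$-line bundle $\mathcal{O}_X(1)$. Reductive quotients of smooth varieties are of klt type~\cite{BGLM}, so $X$ is klt.

In the chart above, $dx=p\cdot dy_{\mathrm{Haar}}\wedge dz$. This proves the last statement.
\end{proof}

\subsection{Known Criteria}

Let $X$ be a $\Q$-Fano variety with an action of a torus $T$. Let $\rho$ be a smooth positive function on the moment polytope of $K_X^{-1}$, taken with its canonical linearization. A $\rho$-soliton is a solution of
\begin{align*}
 \rho(\mu_\phi)\,(\sqrt{-1}\partial\bar\partial\phi)^n=e^{-\phi},
\end{align*}
where $e^{-\phi}$ is a metric on $K_X^{-1}$ and $\mu_\phi$ is its moment map. It is a KE metric if $\rho$ is constant, and a KRS metric if $\log\rho$ is linear. On singular varieties, metrics are understood in the usual weak sense, as in~\cite{HL}.

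Let $v$ be a $T$-invariant divisorial valuation, with log discrepancy $A(v)$. Choose a basis $\{s_\beta\}$ of $H^0(K_X^{-k})$ which consists of $T$-eigenvectors, with weights $\tau_\beta$, and which is adapted to the filtration defined by $v$. Put
\begin{align*}
 S_\rho(v)=\lim_{k\to\infty}\frac{\sum_\beta\rho(\tau_\beta/k)\,v(s_\beta)/k}{\sum_\beta\rho(\tau_\beta/k)} .
\end{align*}
We call $\rho$ \emph{balanced} if the same weighted mean of the vectors $\tau_\beta/k$ tends to zero. This is the vanishing of the weighted Futaki invariant on $T$.

For a real cocharacter $\xi$ of $T$, the twist $v_\xi$ is the $T$-invariant valuation with $v_\xi(f)=v(f)+\langle\xi,\chi\rangle$ for every rational function $f$ of weight $\chi$. If $v$ has rational values and $\xi$ is rational, then $v_\xi$ is divisorial or trivial.

The following result is the existence theorem of Han and Li, combined with their valuative criterion. The case of constant $\rho$ is due to C. Li~\cite{Li22}.

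\begin{proposition}[\cite{HL}]
Let a connected reductive group $\hG$, with connected center $T$, act on a $\Q$-Fano variety $X$. Let $\rho$ be balanced. Suppose there is a number $\delta>1$ such that every $\hG$-invariant divisorial valuation $v$ has a twist satisfying
\begin{align*}
 A(v_\xi)\geq\delta\,S_\rho(v_\xi).
\end{align*}
Then $X$ admits a $\rho$-soliton.
\label{prop: HL}
\end{proposition}

\begin{proposition}[\cite{TZ}, \cite{DS}]
If a Fano manifold admits a KRS metric, then the K\"ahler Ricci flow starting from any metric in $2\pi c_1$ converges to it, modulo automorphisms.
\label{prop: flow}
\end{proposition}

\begin{proposition}[\cite{AJL}; \cite{Li21} for singular $X$]
Let $\ell$ be a positive affine function on the moment polytope of an $n$-dimensional $\Q$-Fano variety $X$. If $X$ admits an $\ell^{-n-2}$-soliton, then the cone $\Spec\bigoplus_k H^0(K_X^{-k})$ admits a Ricci flat K\"ahler cone metric.
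\label{prop: sasaki}
\end{proposition}

We need one result from invariant theory.

\begin{proposition}[\cite{Kempf}]
Let a semisimple group act linearly on a vector space. If the stabilizer of a vector is contained in no proper parabolic subgroup, then the orbit of that vector is closed.
\label{prop: kempf}
\end{proposition}

Since $G'$ acts irreducibly on every $V_i$, it lies in no proper parabolic subgroup of $\Gamma'$. Therefore \emph{every $G$-fixed vector in a representation of $\Gamma$ has a closed $\Gamma'$-orbit}.

\section{Plurianticanonical Sections and Invariant Valuations}

\subsection{Distribution of Highest Weights}

The group $\Gamma$ acts on $\C[\Orb]$ by right translation. We write its weights as $\lambda=(\lambda_{ij})$, with $1\leq i\leq q$ and $1\leq j\leq N_i$. The restriction of $\lambda$ to $T$ is
\begin{align*}
 \tau(\lambda)=\Big(\sum_j\lambda_{1j},\ \dots,\ \sum_j\lambda_{qj}\Big).
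\end{align*}
For dominant $\lambda$, let $F_\lambda$ be the irreducible $\Gamma$-module with highest weight $\lambda$. Let $M_\lambda\subset\C[\Orb]$ be the finite dimensional space of highest weight vectors of weight $\lambda$.

The algebra $\bigoplus M_\lambda$ is a finitely generated domain. By the standard asymptotics of multiplicities (cf.~\cite{Ok}, \cite{KK}), the limit
\begin{align*}
 \sigma=\lim_{k\to\infty}k^{-d}\sum_\lambda\dim M_\lambda\cdot\dim F_\lambda\cdot\delta_{\lambda/k}
\end{align*}
exists and is a nonzero Radon measure. It is the Duistermaat--Heckman measure of $\Orb$. Its support is a convex cone, and it is homogeneous of degree $d$:
\begin{align*}
 \int F(c\lambda)\,d\sigma=c^{-d}\int F(\lambda)\,d\sigma\qquad(c>0).
\end{align*}
In particular, an affine hyperplane which misses the origin has measure zero.

Let $\mathcal U$ be the group of characters of $\Gamma$ which are trivial on $G$. Its elements are invertible functions on $\Orb$. Hence the support of $\sigma$ contains the linear span of their weights. The map $\tau$ sends both this span and the whole support onto the annihilator of $\ft\cap\fg$.

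Define
\begin{align*}
 \Pi=\{\lambda\mid\lambda_{ij}\geq-m_i\ \text{for all } i,j\},\qquad
 w(\lambda)=\mathbf 1_\Pi(\lambda)\prod_{i,j}\Big(1+\frac{\lambda_{ij}}{m_i}\Big)^{m_i-N_i}.
\end{align*}
Since $W$ is positive, some combination of the components of $\tau$ with positive coefficients vanishes on the support of $\sigma$. So the measure $w\,d\sigma$ has compact support.

\begin{lemma}
The highest weight spaces of $\hG$ in $R_k$ are the spaces $p^kM_\lambda$ with $\lambda\in k\Pi$. A nonzero element of $p^kM_\lambda$ generates an irreducible $\hG$-module of dimension
\begin{align}
 c_0\,k^{n-d}\,\dim F_\lambda\cdot\big(w(\lambda/k)+o(1)\big),
 \label{eqn: weyl}
\end{align}
where $c_0>0$ is a constant and the error is uniform in $\lambda$. In the canonical linearization, $T$ acts on this module with weight $\tau(\lambda)$.
\label{lem: sections}
\end{lemma}

\begin{proof}
The algebra of highest weight vectors of $\hG$ in $\C[W]$ is generated by the $j\times j$ minors taken from the first $j$ columns of $x_i$, for $j\leq N_i$. Thus these vectors are exactly the polynomials in $y=(y_i)$ which are highest weight vectors for $\Gamma$.

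A highest weight vector of weight $\mu$ in $\C[\Gamma]$ is a polynomial if and only if all $\mu_{ij}\geq0$. Dividing by $p^k$ gives the first statement, with $\mu_{ij}=km_i+\lambda_{ij}$.

By Weyl's formula, the irreducible $\hG$-module with highest weight $\mu$ has dimension
\begin{align*}
 \dim F_\lambda\cdot\prod_i\ \prod_{j\leq N_i<l\leq m_i}\frac{\mu_{ij}+l-j}{l-j}.
\end{align*}
Together with (\ref{eqn: dim}), this gives (\ref{eqn: weyl}).

Finally, $T$ preserves $\omega\wedge dz$. So $p$ has weight zero in the canonical linearization.
\end{proof}

We regard $\rho$ as a function of $\lambda$ through the map $\tau$. By the lemma, $\rho$ is balanced if and only if $\int\tau\,\rho\,w\,d\sigma=0$.

\subsection{Uniform Bounds for Invariant Valuations}

\begin{definition}
A valuation $v$ on $X$ is called normalized if it is $\hG$-invariant, is divisorial or trivial, and satisfies $v(u)=0$ for all $u\in\mathcal U$.
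\end{definition}

The group $\mathcal U$ embeds in the character group of $T$. So for every $\hG$-invariant prime divisor $E$ over $X$, some rational twist of $\ord_E$ is normalized.

We record two consequences of invariance. First, $v$ is trivial on the function field of the product of Grassmannians, because that product is projective and homogeneous. So $v$ vanishes on the entries of the $z_i$. Second, the subspaces $\{v\geq c\}$ of $\C[\Orb]$ are $\Gamma$-submodules, and those of $R_k$ are $\hG$-submodules. So $v$ is constant on the nonzero elements of each irreducible submodule.

\begin{lemma}
If $v$ is normalized, then $v(f)\leq0$ for every $\lambda$ and every nonzero $f\in M_\lambda$.
\label{lem: negative}
\end{lemma}

\begin{proof}
Let $F\subset\C[\Orb]$ be the irreducible module generated by $f$. Evaluation gives an equivariant map $e:\Orb\to F^*$. The image $e_0$ of the base point is a nonzero $G$-fixed vector. By Proposition~\ref{prop: kempf}, its $\Gamma'$-orbit is closed. Hence there is a $\Gamma'$-invariant homogeneous polynomial $I$ on $F^*$, of some degree $b>0$, with $I(e_0)\neq0$.

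The function $I\circ e$ is $\Gamma'$-invariant, and it is an eigenfunction of $T$ because $T$ acts on $F$ by scalars. It is therefore a nonzero multiple of an element of $\mathcal U$. It is also a homogeneous polynomial of degree $b$ in elements of $F$, all of which have valuation $v(f)$. Thus
\begin{align*}
 0=v(I\circ e)\geq b\,v(f). \tag*{\qedhere}
\end{align*}
\end{proof}

Next we measure the size of $v$. The trace form of $\Lie\Gamma$ is nondegenerate on $\fg$. Let $P_0\in\End(\Lie\Gamma)$ be the orthogonal projection onto $\fg$. It commutes with $\Ad(G)$, so the formula
\begin{align*}
 P(y)=\Ad(y)^{-1}\,P_0\,\Ad(y)
\end{align*}
defines a matrix valued function on $\Orb$. Let $P_{\alpha\beta}$ be its entries in some basis, and put
\begin{align*}
 t=t(v)=-\min_{\alpha,\beta}v(P_{\alpha\beta}).
\end{align*}
We have $t\geq0$, because $\tr P$ is a nonzero constant.

\begin{lemma}
If $v$ is normalized, then $A(v)\geq v(p)-d\cdot t$.
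\label{lem: discrepancy}
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_l$ be a basis of $\mathcal U$. Consider the $\Gamma$-invariant holomorphic quadratic form
\begin{align*}
 B=\tr(dP\cdot dP)+\sum_{j=1}^l(d\log u_j)^2
\end{align*}
on the tangent bundle of $\Orb$.

\begin{clm}
The form $B$ is nondegenerate.
\end{clm}

It is enough to check this at the base point. There the tangent space is
\begin{align}
 \Lie\Gamma/\fg=\big(\Lie\Gamma'/[\fg,\fg]\big)\oplus\big(\ft/(\ft\cap\fg)\big).
 \label{eqn: split}
\end{align}
The forms $d\log u_j$ vanish on the first summand, and they are a basis of the dual of the second. The differential $dP$ vanishes on the second summand. So we must show that $\tr(dP\cdot dP)$ is nondegenerate on the first.

Choose a compact real form $\fu$ of $\Lie\Gamma$ such that $\fg\cap\fu$ is a real form of $\fg$. For $\eta\in\fu$, the operator $dP(\eta)=[P_0,\ad\eta]$ is symmetric on the Euclidean space $\fu$. Hence $\tr(dP(\eta)^2)>0$ unless $\eta$ normalizes $\fg$. Every derivation of $[\fg,\fg]$ is inner, and the centralizer of $[\fg,\fg]$ in $\Lie\Gamma$ is $\ft$ by Schur's lemma. So the normalizer of $\fg$ is $[\fg,\fg]+\ft$. Thus $\tr(dP\cdot dP)$ is positive definite on a real form of the first summand of (\ref{eqn: split}), and the Claim follows.

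\medskip

By invariance, $\det B$ is a nonzero constant multiple of $\omega^{\otimes2}$. The Cauchy--Binet formula then gives
\begin{align}
 (\omega\wedge dz)^{\otimes2}=\sum_{I,J}c_{IJ}\,(\eta_I\wedge dz)\otimes(\eta_J\wedge dz).
 \label{eqn: binet}
\end{align}
Here the $c_{IJ}$ are constants, and each $\eta_I$ is a wedge product of $d$ of the forms $dP_{\alpha\beta}$ and $d\log u_j$.

The lemma is clear if $v$ is trivial, so by scaling we may assume $v=\ord_E$. For a rational volume form $\Omega$, put $a(\Omega)=1+\ord_E\Omega$. A wedge product of logarithmic differentials of rational functions has at most a simple pole along $E$, so it has $a\geq0$. Now write $df=f\,d\log f$ for each entry $f$ of $P$ and of the $z_i$. Since $v(P_{\alpha\beta})\geq-t$ and $v$ vanishes on the entries of the $z_i$, we obtain
\begin{align*}
 a(\eta_I\wedge dz)\geq-d\cdot t.
\end{align*}
By (\ref{eqn: binet}), the same bound holds for $a(\omega\wedge dz)$. By Lemma~\ref{lem: fano}, this number equals $A(v)-v(p)$.
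\end{proof}

\begin{lemma}
There is a constant $C>0$, independent of $v$, such that $v(p)\leq Ct$ for every normalized $v$.
\label{lem: size}
\end{lemma}

\begin{proof}
The torus $T$ fixes $P_0$. So the image $P(\Orb)$ is a $\Gamma'$-orbit, and it is closed by Proposition~\ref{prop: kempf}. The map
\begin{align*}
 (P,u_1,\dots,u_l):\ \Orb\longrightarrow P(\Orb)\times(\C^*)^l
\end{align*}
is an equivariant map between homogeneous spaces of $\Gamma$. By the Claim above it is an immersion, hence a finite covering. Therefore $\C[\Orb]$ is integral over $\C[P_{\alpha\beta},u_j^{\pm1}]$. It follows that each fixed $f\in\C[\Orb\times\A]$ satisfies $v(f)\geq-C_f\,t$, with $C_f$ independent of $v$.

Apply this to $s/p^k$, where $s\in R_k$ runs through a finite set of generators of $\bigoplus R_k$. We find a constant $C$ such that $v(s/p^k)\geq-Ckt$ for all $k$ and all $s\in R_k$. For sufficiently divisible $k$, some $s\in R_k$ has $v(s)=0$. This gives $v(p)\leq Ct$.
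\end{proof}

\subsection{Reduction to an Integral Inequality}

We call a real weight $\gamma$ \emph{short} if
\begin{align*}
 \tau(\gamma)=0\qquad\text{and}\qquad\sum_{i,j}|\gamma_{ij}|\leq4 .
\end{align*}
Every weight of $\End(\Lie\Gamma)$ is a sum of at most two roots, so it is short.

\begin{theorem}
Suppose $\rho$ is balanced, and every short weight $\gamma$ satisfies
\begin{align}
 \int_0^\infty\!\!\int\rho(\lambda)\,w(\lambda+s\gamma)\,d\sigma(\lambda)\,ds\ \geq\ D\int\rho\,w\,d\sigma .
 \label{eqn: shift}
\end{align}
Here $\rho$ is extended by zero outside the moment polytope. Then $X$ admits a $\rho$-soliton.
\label{thm: criterion}
\end{theorem}

\begin{proof}
Let $v$ be normalized. For each $\lambda\in k\Pi$, choose a basis of $M_\lambda$ adapted to $v$. Multiply it by $p^k$, and choose bases of the irreducible $\hG$-modules generated by its elements. This gives a basis $\{s_\beta\}$ of $R_k$ adapted to $v$. Put
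\begin{align*}
 \psi_\beta=-\frac1k\,v(s_\beta/p^k).
\end{align*}
By Lemma~\ref{lem: negative}, all $\psi_\beta\geq0$. Let $\mathbb P_k$ be the probability measure on the basis with weights proportional to $\rho(\tau_\beta/k)$. Then
\begin{align}
 S_\rho(v)=v(p)-\lim_{k\to\infty}\int_0^\infty\mathbb P_k(\psi\geq c)\,dc .
 \label{eqn: S}
\end{align}

\begin{clm}
We have $S_\rho(v)\leq v(p)-Dt$.
\end{clm}

If $t=0$, this follows from (\ref{eqn: S}). Suppose $t>0$. The entries of $P$ span a $\Gamma$-submodule of $\C[\Orb]$, and $v$ equals $-t$ on one of its irreducible summands. So there are a short dominant weight $\gamma$ and a function $f\in M_\gamma$ with $v(f)=-t$.

Fix $s>0$ and let $j=\lceil sk\rceil$. By Lemma~\ref{lem: negative}, every nonzero element of the subspace
\begin{align*}
 f^jM_\lambda\subset M_{\lambda+j\gamma}
\end{align*}
has valuation at most $-jt$. Hence $\{v>-jt\}$ has codimension at least $\dim M_\lambda$ in $M_{\lambda+j\gamma}$. Equivalently, at least $\dim M_\lambda$ elements of the adapted basis of $M_{\lambda+j\gamma}$ have $v\leq-jt$.

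Since $\gamma$ is dominant, $\dim F_{\lambda+j\gamma}\geq\dim F_\lambda$. Since $\tau(\gamma)=0$, the shift does not change $\rho$. Summing over $\lambda$ and using Lemma~\ref{lem: sections}, we obtain
\begin{align*}
 \liminf_{k\to\infty}\mathbb P_k(\psi\geq st)\ \geq\
 \frac{\int\rho(\lambda)\,w(\lambda+s\gamma)\,d\sigma}{\int\rho\,w\,d\sigma}.
\end{align*}
Now integrate in $s$. The Claim follows from Fatou's lemma, (\ref{eqn: shift}) and (\ref{eqn: S}).

\medskip

Combining the Claim with Lemma~\ref{lem: discrepancy}, we get
\begin{align*}
 A(v)-S_\rho(v)\geq(D-d)\,t\geq t .
\end{align*}
By Lemma~\ref{lem: size}, $S_\rho(v)\leq v(p)\leq Ct$. So every normalized valuation satisfies
\begin{align*}
 A(v)\geq(1+C^{-1})\,S_\rho(v).
\end{align*}
Every invariant divisorial valuation has a normalized twist, so Proposition~\ref{prop: HL} applies.
\end{proof}

\section{K\"ahler Ricci Flow on the Quotients}

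\subsection{Verification of the Integral Inequality}

The measure $\sigma$ is hard to compute. The next lemma uses nothing about it except homogeneity.

\begin{lemma}
Assume (\ref{eqn: large}). Let $\sigma'$ be a Radon measure on the space of real weights, homogeneous of degree at most $D$. Let $\zeta\in\R^q$ and put $e^{-\Phi}=w\,e^{\langle\zeta,\tau\rangle}$. Suppose that
\begin{align*}
 0<Z=\int e^{-\Phi}d\sigma'<\infty,\qquad \int\tau\,e^{-\Phi}d\sigma'=0,
\end{align*}
the second integral being absolutely convergent. Then every short weight $\gamma$ satisfies
\begin{align*}
 \int_0^\infty\!\!\int_\Pi e^{-\Phi(\lambda+s\gamma)}\,d\sigma'(\lambda)\,ds\geq DZ .
\end{align*}
\label{lem: concentration}
\end{lemma}

\begin{proof}
Note that $\gamma_{ij}=0$ whenever $N_i=1$. If $\gamma=0$, the left side is infinite. So we may assume that some $N_i\geq2$, and hence $D\geq4$. Put
\begin{align*}
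 m=\min\{m_i\mid N_i\geq2\},\qquad \epsilon=\sqrt{D/m},\qquad s_0=\frac1{16\epsilon},\qquad x_{ij}=\frac{\lambda_{ij}}{m_i}.
\end{align*}
Let $\E$ denote the mean for the probability measure $Z^{-1}e^{-\Phi}\sigma'$.

\setcounter{claim}{0}
\begin{claim}
With probability at least $\frac12$, we have $|x_{ij}|\leq2.9\,\epsilon$ for all $i,j$ with $N_i\geq2$.
\label{claim: small}
\end{claim}

By homogeneity, $\int e^{-\Phi(\lambda/2)}d\sigma'\leq2^DZ$. Therefore $\E\big[e^{\Phi(\lambda)-\Phi(\lambda/2)}\big]\leq2^D$. Up to a linear function of $\tau$, the exponent equals
\begin{align*}
 \sum_{i,j}(m_i-N_i)\,h(x_{ij}),\qquad\text{where}\quad h(x)=\frac x2+\log\frac{2+x}{2+2x}.
\end{align*}
We have $h(0)=0$ and
\begin{align*}
 h'(x)=x\cdot\frac{x+3}{2(1+x)(2+x)} .
\end{align*}
The fraction is positive for $x>-1$, and it is at least $\frac13$ on $(-1,1]$. So $h(x)\geq\frac16\min(x^2,1)$. Since $\E[\tau]=0$, Jensen's inequality gives
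\begin{align*}
 \E\Big[\sum_{i,j}(m_i-N_i)\min(x_{ij}^2,1)\Big]\leq6D\log2<4.16\,D .
\end{align*}
By Markov's inequality, the sum is at most $8.32\,D$ with probability at least $\frac12$. If $N_i\geq2$, then $m_i-N_i\geq0.999\,m$, and so $\min(x_{ij}^2,1)\leq8.4\,\epsilon^2<1$. This proves Claim~\ref{claim: small}.

\begin{claim}
If $w(\lambda)>0$ and $\lambda$ satisfies the bounds of Claim~\ref{claim: small}, then $\Phi(\lambda+s\gamma)\leq\Phi(\lambda)+s/s_0$ for $0\leq s\leq s_0$.
\label{claim: slope}
\end{claim}

Only the coordinates with $N_i\geq2$ move. We have $|\gamma_{ij}|\leq2$ and $2s_0/m=\epsilon/(8D)$. So these coordinates satisfy $|x_{ij}|\leq3\epsilon\leq\frac14$ along the whole segment. Using $\tau(\gamma)=0$, we compute
\begin{align*}
 \frac{d}{ds}\Phi(\lambda+s\gamma)
 &=-\sum_{i,j}\Big(1-\frac{N_i}{m_i}\Big)\frac{\gamma_{ij}}{1+x_{ij}}
 =\sum_{i,j}\Big(1-\frac{N_i}{m_i}\Big)\frac{\gamma_{ij}\,x_{ij}}{1+x_{ij}}\\
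 &\leq4\cdot\frac43\cdot3\epsilon=\frac1{s_0}.
\end{align*}
This proves Claim~\ref{claim: slope}.

\medskip

By the two claims, the integral in the lemma is at least
\begin{align*}
 \frac Z2\int_0^{s_0}e^{-s/s_0}\,ds=\frac{1-e^{-1}}{32}\sqrt{\frac mD}\;Z
 \geq\frac{(1-e^{-1})\sqrt{3000}}{32}\,DZ>DZ . \tag*{\qedhere}
\end{align*}
\end{proof}

\subsection{Convergence of the Flow}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
By Lemma~\ref{lem: fano}, $X$ is $\Q$-Fano. The function $w$ is positive near the origin, and the support of $\sigma$ contains the span of the weights of $\mathcal U$. So the origin lies in the relative interior of the support of $\tau_*(w\,\sigma)$. Consequently the convex function
\begin{align*}
 \zeta\longmapsto\int e^{\langle\zeta,\tau\rangle}\,w\,d\sigma
\end{align*}
attains its minimum. At a minimum point, $\rho=e^{\langle\zeta,\tau\rangle}$ is balanced.

Lemma~\ref{lem: concentration} with $\sigma'=\sigma$ gives (\ref{eqn: shift}). By Theorem~\ref{thm: criterion}, $X$ has a KRS metric. If $q=1$, positivity gives $T\subset G$. Then $\tau$ vanishes on the support of $\sigma$, and the metric is KE. The statement about the flow is Proposition~\ref{prop: flow}.
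\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: quiver}]
Let $G=\prod\GL_{a_\alpha}$. For each pair of adjacent vertices $\alpha\to\beta$, take the irreducible representation $\Hom(\C^{a_\alpha},\C^{a_\beta})$, with multiplicity equal to the number of arrows. The resulting $W$ is positive because $Q$ is acyclic. It is free in codimension one by Lemma~\ref{lem: free}.

The canonical stability condition corresponds to the character $\theta$, so the moduli space is $X$ (\cite{King}, \cite{FRS}). Theorem~\ref{thm: main} now applies. For the Kronecker quiver we have $q=1$ and $D=(ab)^2$. If $a$ and $b$ are coprime, every semistable representation is stable, and $X$ is smooth.
\end{proof}

\subsection{Ricci Flat Cones}

\begin{proof}[Proof of Theorem~\ref{thm: cone}]
Let $G$ be generated by the image of $H$ and the scalar matrices. Then $W$ is positive, and it is free in codimension one by Lemma~\ref{lem: free}. Since $\theta$ is trivial on $H$, the ring $\bigoplus R_k$ is a Veronese subring of $\C[W]^H$. The finite map
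\begin{align*}
 \Spec\C[W]^H\longrightarrow\Spec\textstyle\bigoplus R_k
\end{align*}
is \'etale on the open $\hG$-orbit $H\backslash W^\circ$. The complement of this orbit has codimension at least two, by the count in Lemma~\ref{lem: free}. So it is enough to find a Ricci flat K\"ahler cone metric on the target and pull it back.

On the support of $\sigma$ we have $\sum_{i,j}\lambda_{ij}=0$. Let $\mathbf m$ be the weight with entries $\mathbf m_{ij}=m_i$. Define $\sigma'$ to be the image of $db\otimes\sigma$ under the map
\begin{align*}
 (b,\lambda')\longmapsto b\,\mathbf m+\lambda',\qquad b\in\R .
\end{align*}
It is homogeneous of degree $d+1\leq D$.

For $\sigma'$-almost every point $\hat\lambda\in\Pi$, we can write $\hat\lambda=c(\mathbf m+\lambda)-\mathbf m$, with $c>0$ and with $\lambda\in\Pi$ in the support of $\sigma$. In these coordinates,
\begin{align*}
 d\sigma'=c^d\,dc\,d\sigma(\lambda),\qquad w(\hat\lambda+cs\gamma)=c^{\,n-d}\,w(\lambda+s\gamma).
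\end{align*}
Given $\zeta\in\R^q$, put $\ell(\lambda)=-\langle\zeta,\tau(\mathbf m+\lambda)\rangle$. Every affine function on the moment polytope of $X$ has this form. In the notation of Lemma~\ref{lem: concentration},
\begin{align}
 e^{-\Phi}d\sigma'=e^{\ell(0)}\,c^n e^{-c\ell(\lambda)}\,w(\lambda)\,dc\,d\sigma(\lambda).
 \label{eqn: polar}
\end{align}

If $\ell$ is positive on the polytope, this gives $Z=n!\,e^{\ell(0)}\int\ell^{-n-1}w\,d\sigma$. The last integral is the volume function of Martelli, Sparks and Yau~\cite{MSY}, which tends to infinity at the boundary of the cone of positive affine functions (cf.~\cite{LiXu}). The origin is in the relative interior of the polytope, so $Z$ is a proper function on this cone. We take $\ell$ to be a minimum point. Then $\E[\tau(\hat\lambda)]=0$.

Adding the components of this identity gives $\E[c]=1$, and then $\E[c\,\tau(\lambda)]=0$. Put $\rho=\ell^{-n-2}$ and integrate (\ref{eqn: polar}) in $c$. The second identity says that $\rho$ is balanced. The first says that
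\begin{align*}
 Z=(n+1)!\,e^{\ell(0)}\int\rho\,w\,d\sigma .
\end{align*}
For a short weight $\gamma$, the substitution $s\mapsto cs$ gives in the same way
\begin{align*}
 \int_0^\infty\!\!\int_\Pi e^{-\Phi(\hat\lambda+s\gamma)}\,d\sigma'\,ds
 =(n+1)!\,e^{\ell(0)}\int_0^\infty\!\!\int_\Pi\rho(\lambda)\,w(\lambda+s\gamma)\,d\sigma\,ds .
\end{align*}
So Lemma~\ref{lem: concentration} implies (\ref{eqn: shift}). By Theorem~\ref{thm: criterion}, $X$ has an $\ell^{-n-2}$-soliton, and Proposition~\ref{prop: sasaki} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: bundles}]
Let $E=\bigoplus E_\alpha^{\oplus a_\alpha}$ be a polystable bundle, where the $E_\alpha$ are distinct stable bundles of the same slope and of ranks $r_\alpha$. Put $H=\Aut E=\prod\GL_{a_\alpha}$ and $W=H^1(\End_0E)$. By Luna's slice theorem (cf.~\cite{Las}), the germ of $M$ at $E$ is biholomorphic to the germ of $\Spec\C[W]^H$ at its vertex.

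By Riemann--Roch,
\begin{align*}
 \dim\Ext^1(E_\alpha,E_\beta)=r_\alpha r_\beta(g-1)+\delta_{\alpha\beta}.
\end{align*}
This is symmetric in $\alpha$ and $\beta$, so $W$ has trivial determinant. The irreducible summands of $W$ are among $\Hom(\C^{a_\alpha},\C^{a_\beta})$ with $\alpha\neq\beta$, the adjoint representations $\mathfrak{sl}_{a_\alpha}$, and the trivial representation. Each summand that occurs has multiplicity at least $g-1$. Moreover
\begin{align*}
 D\leq\Big(\sum_\alpha a_\alpha^2\Big)^2\leq r^4 .
\end{align*}
Hence Theorem~\ref{thm: cone} applies when $g-1\geq3000r^{12}$.
\end{proof}

\end{document}
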